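\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}

\newcommand{\mk}{\Bbbk}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\PD}{\mathcal{PD}}
\newcommand{\OB}{\mathcal{OB}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\spz}{\rightsquigarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FP}{FP}
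\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{ddef}[subsubsection]{Definition}
\newtheorem{ex}[subsubsection]{Example}

\title[The modular periplectic Deligne category]{The modular periplectic Deligne category:\\ thick tensor ideals and their dominance order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the lattice of thick tensor ideals of the periplectic Deligne category in every odd characteristic $p$. The cells are labelled by the finite sets of simple objects, up to parity, of the higher Verlinde category $\Ver_{p^\infty}$. Inclusions are given by a dominance order whose Cartan matrix is two minus the McKay matrix of $\Ver_{p^r}$. The same order describes all inclusions between thick tensor ideals in Deligne's category for the general linear group and, for $p>n$, in the category of tilting modules for $GL_n$.
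\end{abstract}
\maketitle

\section*{Introduction}

In characteristic zero, Coulembier and Ehrig \cite{CE} proved that the thick tensor ideals of the periplectic Deligne category $\PD$ form one chain, and that this chain records which objects vanish on the periplectic supergroups $P(n)$. There are parallel results for the general linear and orthogonal Deligne categories \cite{Cm,CH}, and for ideals of morphisms \cite{Co1}. In characteristic $p$ the blocks of the periplectic Brauer algebras are known \cite{BCD}, but the combinatorics used in \cite{CE} no longer describes tensor products. The modular problem for the general linear Deligne category is discussed in \cite{CEO3}. For $p>n$ it contains the problem for tilting modules of $GL_n$, whose cells are the subject of a conjecture of Achar, Hardesty and Riche \cite{AHR}.

We give {\em a classification of the thick tensor ideals of $\PD$, with all their inclusions, in every odd characteristic}. The role of super vector spaces is taken over by the higher Verlinde category $\Ver_{p^\infty}=\bigcup_r\Ver_{p^r}$ of \cite{BEO,Co2}. An object $X$ of this category defines a functor from $\PD$ which sends the generator to $X\oplus\Pi X^\ast$. Let $\sP_X$ be the class of objects it kills. We show that {\em the non-zero prime thick ideals correspond bijectively to semisimple objects $X$, up to parity, and the cells to multiplicity free ones}. Our main result is the description of the inclusions. If $X,Y\in\Ver_{p^r}$ and $v_r$ is the class of the generator of $\Ver_{p^r}$, then
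$$\sP_X\subseteq\sP_Y\quad\Longleftrightarrow\quad [X]-[Y]=(2-v_r)[Z]\;\mbox{ for an object $Z$ of $\Ver_{p^r}$},$$
where classes are taken in the Grothendieck ring modulo parity. Thus {\em prime ideals behave like dominant weights, and inclusion is the dominance order}. The thick ideals are the upward closed sets of cells.

Without the identification of parities, the same criterion holds for the general linear Deligne category. This gives {\em the order on the cells of tilting modules for $GL_n$ when $p>n$}. For $r=1$ we recover the dominance order on partitions, which governs the quantum case \cite{Os}. We also determine {\em which objects of $\PD$ vanish on $P(n)$}.

The inequalities which define the order are detected by the top non-vanishing alternating power of $X\otimes P$, for $P$ projective in $\Ver_{p^r}$. Alternating powers were introduced in \cite{CEO1}. Conversely, we generate the order by three families of degenerations. One of them is specific to the periplectic case, and comes from a self-dual matrix factorisation of $y^p$.

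Prime ideals attached to Verlinde categories were studied for symmetric groups in \cite{Co3,Co4,Co5}. Our Section~\ref{SecGen} adapts the fractional closure of O'Sullivan \cite{OS} to characteristic $p$, and uses the ideals $\mathbf{I}^{\max}$ of \cite{CEO3}. Its use of identities in symmetric group algebras was suggested by \cite{EP}. We rely on two results from the recent preprint \cite{CF} of Coulembier and Flake, stated in Theorem~\ref{ThmCited}(ii) and in \eqref{eqCF}. We do not treat $p=2$, we do not classify ideals of morphisms, and we do not give a rule which reads off the cell of an indecomposable object from its partition.

Section~\ref{SecPrel} fixes notation and defines the order. In Section~\ref{SecGen} we attach a tensor category to a prime ideal, and in Section~\ref{SecPrime} we use it to find all prime ideals. Sections~\ref{SecAlt} and~\ref{SecDeg} prove the two directions of the criterion for inclusion. The classification and its consequences are collected in Section~\ref{SecMain}.

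\section{Preliminaries}\label{SecPrel}

We work over an algebraically closed field $\mk$ of characteristic $p>2$. Categories and functors are $\mk$-linear, and monoidal ones are symmetric. A {\em pseudo-tensor category} is a rigid Karoubian monoidal category with finite dimensional morphism spaces and $\End(\unit)=\mk$. A {\em tensor category} is moreover abelian with objects of finite length, and a {\em tensor functor} is an exact monoidal functor between such categories. We write $[\cC]_\oplus$ for the split Grothendieck ring and $[\cA]$ for the Grothendieck ring. The $\mathrm{Ob}$-kernel of a functor is the class of objects it kills.

\subsection{Thick ideals}
A {\em thick ideal} in a pseudo-tensor category is a class of objects closed under isomorphism, finite direct sums, summands and tensoring with arbitrary objects. A proper thick ideal is {\em prime} if its complement is closed under tensor products. The term {\em tensor ideal} will refer to ideals of morphisms. Let $\langle A\rangle$ be the thick ideal generated by $A$. Indecomposable objects $R,R'$ are in the same {\em cell} if $\langle R\rangle=\langle R'\rangle$.

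For $R$ indecomposable, the largest thick ideal which does not contain $R$ is
$$\sQ_R=\{A\,|\,R\notin\langle A\rangle\}.$$
It is prime, since $R$ is a summand of $R\otimes R^\ast\otimes R$. We have $R'\in\langle R\rangle$ if and only if $\sQ_{R'}\subseteq\sQ_R$.

\subsection{Deligne categories}
For $t\in\mathbb{F}_p$, let $\OB_t$ be the Karoubi envelope of the oriented Brauer category, with generator $U$ of dimension $t$. Every object $X$ of dimension $t$ in a rigid Karoubian monoidal category defines a monoidal functor with $U\mapsto X$.

We turn the supercategory $\PD$ of \cite{CE} into an ordinary category by adjoining a parity shift $\Pi$ and keeping the even morphisms, as in \cite{BE}. This does not change the thick ideals. Again $U$ denotes the generator. An {\em odd line} is an object $\Pi$ with $\Pi\otimes\Pi\cong\unit$ and self-braiding $-1$. By the presentation in \cite[Theorem~3.2.1]{KT}, a non-degenerate symmetric pairing from $X\otimes X$ to an odd line defines a monoidal functor from $\PD$ with $U\mapsto X$. Replacing $X$ by $\Pi X$ interchanges symmetric and antisymmetric pairings. Every object of the form $Y\oplus\Pi Y^\ast$ has such a pairing.

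The symbol $\cD$ stands for either $\PD$ or $\OB_t$. Extending the algebraically closed field changes neither the indecomposable objects of $\cD$ nor the multiplicities in their tensor products. {\em We may and do assume that $\mk$ is uncountable.}

\subsection{Adams operations}
For a Karoubian monoidal category $\cC$ and $p\nmid j$, we have the Adams operation $\psi^j$, a ring endomorphism of $[\cC]_\oplus$, see \cite{Be}. For $j$ prime, $\psi^j[A]$ is the difference between the summands of $A^{\otimes j}$ on which a $j$-cycle acts by $1$ and by a primitive $j$th root of unity. These operations commute with monoidal functors and descend to Grothendieck rings of tensor categories. For an idempotent $e\in\mk\mS_n$, the class $[eA^{\otimes n}]$ is a universal rational polynomial in the $\psi^j[A]$, given by the Brauer character of $\mk\mS_ne$.

\begin{lemma}\label{LemGenK}
The ring $\mQ\otimes[\PD]_\oplus$ is generated by $[\Pi]$ and the $\psi^j[U]$. The ring $\mQ\otimes[\OB_t]_\oplus$ is generated by the $\psi^j[U]$ and $\psi^j[U^\ast]$. Hence the $\mathrm{Ob}$-kernel of a monoidal functor from $\cD$ to a tensor category depends only on the classes of the images of $U$ and $\Pi$.
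\end{lemma}
\begin{proof}
In $\PD$, the quotient of $\End(U^{\otimes n})$ by the morphisms which factor through lower powers of $U$, or their parity shifts, is $\mk\mS_n$. An indecomposable object which first appears in $U^{\otimes n}$ is therefore the complement, in some $eU^{\otimes n}$, of objects which appeared earlier. Now use induction. For $\OB_t$ use $U^{\otimes a}\otimes(U^\ast)^{\otimes b}$ and $\mS_a\times\mS_b$. Finally, an object of a tensor category vanishes if and only if its class does.
\end{proof}

\subsection{Higher Verlinde categories}\label{SecVer}
Let $T(i)$ be the indecomposable tilting $SL_2$-module of highest weight $i$, and set $\St_r=T(p^r-1)$. Let $I_r\subset\Tilt SL_2$ be the thick ideal of sums of $T(i)$ with $i\ge p^r-1$. Set $\chi_j=(x^j-x^{-j})/(x-x^{-1})$. The character of every object in $I_r$ is divisible by $\chi_{p^r}$. Writing $N^{(1)}$ for the Frobenius twist, we have $\St_1\otimes T(i)^{(1)}\cong T(p-1+pi)$, see \cite[II.E]{Ja}. We use the following results of \cite{BEO}.
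\begin{enumerate}[(V1)]
\item For $r\ge1$ there is a finite tensor category $\cV_r=\Ver_{p^r}$ and a monoidal functor $\Sigma_r:\Tilt SL_2\to\cV_r$ with $\mathrm{Ob}$-kernel $I_r$. It is full on $I_{r-1}$, and $\Sigma_rI_{r-1}$ is the category of projective objects. The object $\Pi=\Sigma_1T(p-2)$ is an odd line.
\item We have $\cV_r\subset\cV_{r+1}$, and $\cV=\bigcup_r\cV_r$ decomposes as $\cV^+\boxtimes\mathsf{svec}$. Every tensor functor out of $\cV$ is an {\em embedding}: it is fully faithful, with image closed under subquotients. The projective cover of $\Pi$ in $\cV_r$ is $\Sigma_rT(p^r-2)$.
\item The simple objects of $\cV$ are the self-dual objects
$$L_\ba=\bigotimes_{s\ge1}\Sigma_sT(a_s-1),\qquad 1\le a_1<p,\quad 1\le a_s\le p,\quad a_s=1\mbox{ for almost all $s$}.$$
Those in $\cV_r$ have $a_s=1$ for $s>r$. Tensoring with $\Pi$ replaces $a_1$ by $p-a_1$.
\item Taking characters induces $[\cV_r]\cong\mZ[x+x^{-1}]/(\chi_{p^r}/\chi_{p^{r-1}})$. The class $v_r$ of $\Sigma_rT(1)$ is $x+x^{-1}$, and $v_{r-1}=x^p+x^{-p}$. The Frobenius--Perron dimension $\FP$ is evaluation at $q_r=\exp(\pi\sqrt{-1}/p^r)$.
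\end{enumerate}
In (V4), $\psi^j$ is the substitution $x\mapsto x^j$. When $r$ is fixed we write $\ell_c=[\Sigma_rT(c-1)]$ for $1\le c\le p$, and $\ell_0=0$. For $r=1$ we have $\ell_p=0$. We have
\begin{equation}\label{eqMcKay}
v_r\ell_c=\ell_{c-1}+\ell_{c+1}\quad(1\le c<p),\qquad v_r\ell_p=2\ell_{p-1}+v_{r-1}\ell_1\quad(r\ge2).
\end{equation}

\subsection{The dominance order}
We set $\Lambda_r=[\cV_r]$ if $\cD=\OB_t$, and $\Lambda_r=[\cV_r]/([\Pi]-1)$ if $\cD=\PD$. These rings have bases given by the $L_\ba$, where in the second case we take $a_1<p/2$. Inequalities between their elements are meant coefficientwise. Let $\Lambda_r^+$ be the set of non-negative elements and $\Lambda^+=\bigcup_r\Lambda_r^+$. We identify its elements with semisimple objects.

For $X\in\Lambda^+$ define $F_X:\cD\to\cV$ by
$$U\mapsto X\quad\mbox{if $\cD=\OB_t$ and $\dim X=t$},\qquad U\mapsto X\oplus\Pi X^\ast\quad\mbox{if $\cD=\PD$}.$$
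Its $\mathrm{Ob}$-kernel $\sP_X$ is prime. It consists of the objects on which the ring homomorphism $\phi_X=\FP\circ F_X$ vanishes. We write $X\spz Y$ if $\sP_X\subseteq\sP_Y$. In the general linear case this includes the condition $\dim X=\dim Y$.

\begin{ddef}
For $X,Y\in\Lambda_r^+$, we write $X\succeq_rY$ if $X-Y=(2-v_r)Z$ for some $Z\in\Lambda_r^+$.
\end{ddef}
By (V4), $2-v_r$ is not a zero divisor, so this is a partial order. It can be computed recursively. For $r\ge2$, write $X\in\Lambda_r$ uniquely as $\sum_{b=1}^pX_b\ell_b$ with $X_b\in\Lambda_{r-1}$, and set
$$\rho_c(X)=\sum_b\max(b-c,0)\,X_b\;\in\Lambda_{r-1},\qquad 0\le c<p.$$

\begin{lemma}\label{LemRec}
For $r\ge2$, we have $X\succeq_rY$ if and only if there is $\delta\in\Lambda_{r-1}^+$ with
$$\rho_0(X)-\rho_0(Y)=(2-v_{r-1})\delta\qquad\mbox{and}\qquad\rho_c(X)\le\rho_c(Y)+2\delta\quad\mbox{for $0<c<p$}.$$
\end{lemma}
\begin{proof}
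By \eqref{eqMcKay}, the element $(2-v_r)Z$ is sent to $(2-v_{r-1})Z_p$ by $\rho_0$, and to $2Z_p-Z_c$ by $\rho_c$ for $c>0$. The maps $\rho_0,\dots,\rho_{p-1}$ are jointly injective. Take $\delta=Z_p$.
\end{proof}

\section{The tensor category at a prime ideal}\label{SecGen}

Let $c_n(A)$ be the dimension of the image of $\mk\mS_n$ in $\End(A^{\otimes n})$. We call a monoidal category {\em moderate} if $c_n(A)$ is exponentially bounded in $n$ for each $A$. A tensor category has {\em moderate growth} if the length of $A^{\otimes n}$ is exponentially bounded for each $A$; it is then moderate. A monoidal category is {\em integral} if $\unit\neq0$ and tensor products of non-zero morphisms are non-zero.

\subsection{Generic splitting}

\begin{lemma}\label{LemCramer}
Let $f$ be a morphism in a non-zero moderate monoidal category. The morphisms $u:A\to B$ such that $u\otimes f=(B\otimes f)\circ g\circ(A\otimes f)$ for some $g$ form a non-zero tensor ideal.
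\end{lemma}
\begin{proof}
They clearly form a tensor ideal. Take $n\ge1$ minimal such that $s\circ f^{\otimes n}=0$ for some non-zero $s\in\mk\mS_n$. After multiplying $s$ by a permutation, its part $s'$ in $\mk\mS_{n-1}$ is non-zero. By minimality, $u=s'\circ f^{\otimes(n-1)}\ne0$. Now $u\otimes f$ is a linear combination of morphisms $\sigma\circ f^{\otimes n}$ with $\sigma(n)\neq n$. In each of them the last input and the last output lie on different strands, and both strands carry a copy of $f$. Sliding these two copies to the ends gives the required form.
\end{proof}

\begin{prop}\label{PropFrac}
Let $\cC$ be an essentially small additive rigid monoidal category which is integral and moderate. There is a tensor category $\cA$ of moderate growth over a field $\mathbb{K}\supseteq\mk$, and a faithful monoidal functor $\cC\to\cA$ which preserves kernels, such that:
\begin{enumerate}[(i)]
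\item every object of $\cA$ is the cokernel of a morphism in $\cC$;
\item for every morphism $h$ in $\cA$ between objects of $\cC$, there is a non-zero $u:W\to\unit$ in $\cC$ such that $u\otimes h$ lies in $\cC$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider presheaves on $\cC$ with Day convolution. Call $M$ torsion if every $m\in M(A)$ is killed by $M(u\otimes A)$ for some non-zero $u:W\to\unit$. By integrality, the torsion presheaves form a localising subcategory and representable presheaves are torsion free. For $A\in\cC$, the functor $A\otimes-$ is exact and preserves torsion. By Day's reflection theorem \cite{Da}, the quotient $\cS$ is a closed monoidal Grothendieck category. The monoidal functor $\cC\to\cS$ is faithful and preserves kernels.

Every non-zero $u:W\to\unit$ in $\cC$ has torsion cokernel. Hence $\unit$ is simple in $\cS$ and $\mathbb{K}=\End(\unit)$ is a field. A morphism $\unit\to B$ in $\cS$ is represented on a non-zero subpresheaf of $\unit$. By rigidity this proves (ii).

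We show that the tensor product of $\cS$ is exact. Factor a morphism $f$ of $\cC$ as $\iota\circ\pi$ through its image $I$ in $\cS$. By Lemma~\ref{LemCramer} and rigidity, $u\otimes f=f\circ g\circ(W\otimes f)$ for some non-zero $u:W\to\unit$. Cancelling $\iota$ and $W\otimes\pi$ gives
$$u\otimes I=\pi\circ g\circ(W\otimes\iota).$$
For $N\in\cS$, let $\kappa:C\to I\otimes N$ be the kernel of $\iota\otimes N$. The equation shows that $\kappa\circ(u\otimes C)=0$. Since $u\otimes C$ is an epimorphism, $\kappa=0$. So $\iota\otimes N$ is a monomorphism for all $N$. As the target of $f$ is flat, the snake lemma shows that $\coker f$ is flat. Every object of $\cS$ is a filtered colimit of such cokernels, so it is flat too.

For a morphism $f$ between dualisable objects, exactness gives $\underline{\Hom}(\coker f,N)\cong\ker(f^\ast)\otimes N$. Dualisable objects are therefore closed under cokernels and kernels. Since $\unit$ is simple, tensor products of non-zero dualisable objects are non-zero.

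Suppose that $B\in\cC$ has a filtration in $\cS$ with $n$ non-zero layers. Every subobject of $B$ is a directed union of images of morphisms in $\cC$, so we may assume that the layers are dualisable. Then $\mS_n$ freely permutes $n!$ non-zero summands of $(\mathrm{gr}B)^{\otimes n}$, and $c_n(B)=n!$. Now choose $C$ with $c_n(B)\le C^n$ for all $n$. We have $c_n(B^{\otimes m})\le c_n(B)^m\le C^{mn}$ and $n!\ge(n/3)^n$. So the length of $B^{\otimes m}$ is at most $3C^m$. In particular, every subobject of $B$ is the image of a morphism in $\cC$. The subquotients of objects of $\cC$ form the required category $\cA$.
\end{proof}

\subsection{Prime ideals}
Let $\sP$ be a prime thick ideal in a pseudo-tensor category $\cC$. Endomorphism algebras of indecomposable objects are local. Hence there is a largest tensor ideal $J_\sP$ which contains the identity of no object outside $\sP$. It contains the identities of the objects in $\sP$.

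\begin{cor}\label{CorFrac}
Assume that $\overline\cC=\cC/J_\sP$ is moderate. Then there is a tensor category $\cA_\sP$ over $\mk$ of moderate growth, and a monoidal functor $\cC\to\cA_\sP$ with kernel $J_\sP$. Every ring homomorphism $\phi:[\cC]_\oplus\to\mathbb{R}$ which vanishes on precisely the objects of $\sP$ factors through a ring homomorphism $[\cA_\sP]\to\mathbb{R}$.
\end{cor}
\begin{proof}
Every non-zero tensor ideal of $\overline\cC$ contains the identity of a non-zero object. Since $\sP$ is prime, $\overline\cC$ is integral, and Proposition~\ref{PropFrac} yields $\cA_\sP$. For $h$ as in part (ii) of that proposition, the $u$ with $u\otimes h\in\overline\cC$ form a non-zero tensor ideal. So $Q\otimes h\in\overline\cC$ for some non-zero object $Q$. For $h\in\mathbb{K}$ this shows that $h$ is algebraic over $\mk$, so $\mathbb{K}=\mk$.

Similarly, by Lemma~\ref{LemCramer}, every morphism of $\overline\cC$ splits after tensoring with some non-zero object. Thus for $M\in\cA_\sP$ there are $A$ and $Q\ne0$ in $\overline\cC$ with $Q\otimes M\cong A$. Moreover, any given isomorphism, or short exact sequence, in $\cA_\sP$ becomes an isomorphism, or split sequence, in $\overline\cC$ after tensoring with a suitable non-zero object. Hence $\phi(M):=\phi(A)/\phi(Q)$ is well defined, additive and multiplicative.
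\end{proof}

The next argument is modelled on Latyshev's bound for the codimensions of a polynomial identity algebra.

\begin{lemma}\label{LemMod}
The quotient of $\cD$ by a non-zero tensor ideal is moderate.
\end{lemma}
\begin{proof}
Consider $\PD$. The space $\Hom(U^{\otimes2n},\Pi^{\otimes n})$ is spanned by the perfect matchings $m$ of $\{1,\dots,2n\}$. Order these lexicographically by $(m(1),m(2),\dots)$. The largest one is fully nested. The ideal contains a non-zero combination of matchings of $2d$ points, for some $d$. After permuting the points, the fully nested matching occurs in it.

In the quotient, a matching with $d$ mutually nested arcs is therefore a combination of smaller matchings. In a matching without such arcs, we can colour the arcs with fewer than $d$ colours so that no two of one colour are nested. The matching is then determined by the colour of each point and by whether it is a left endpoint. So $\dim\End(U^{\otimes n})\le(2d)^{2n}$ in the quotient. This gives an exponential bound on $\dim\End(A^{\otimes n})$ for every $A$. For $\OB_t$ the same proof applies to matchings of the first $n$ points with the last $n$.
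\end{proof}

\section{The prime thick ideals}\label{SecPrime}

\begin{thm}\label{ThmPrime}
Every non-zero prime thick ideal of $\cD$ equals $\sP_X$ for some $X\in\Lambda^+$.
\end{thm}

\subsection{Incompressible categories}
A tensor category is {\em incompressible} if every tensor functor out of it is an embedding. We need the following two results.

\begin{thm}\label{ThmCited}
\leavevmode
\begin{enumerate}[(i)]
\item \cite{CEO2} Every tensor category of moderate growth admits a tensor functor to an incompressible tensor category of moderate growth.
\item \cite{CF}, see also \cite{OA}. Every finite tensor category admits a tensor functor to some $\cV_r$.
\end{enumerate}
\end{thm}

Let $\cE$ be incompressible of moderate growth and contain $\cV$. An {\em algebra} will be a commutative algebra in $\mathrm{Ind}\,\cE$ which is generated by a subobject of finite length. A {\em point} of an algebra is an algebra morphism to $\unit$.

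\begin{lemma}\label{LemNull}
Let $O$ be an algebra and $Y\subset O$ a subobject of finite length with $Y^n\ne0$ for all $n$. Then some point of $O$ is non-zero on $Y$.
\end{lemma}
\begin{proof}
Divide $O$ by an ideal which is maximal among those containing no $Y^n$. Now every non-zero ideal contains some $Y^n$, so products of non-zero ideals are non-zero. Let $\cC$ have the objects of $\cE$, with morphism spaces $\Hom(A,B\otimes O)$. It is integral and moderate, so Proposition~\ref{PropFrac} gives $\cC\to\cA$. The composite $\cE\to\cA$ is left exact, and hence exact by duality.

Take $c\in\mathbb{K}$. There is a non-zero $u:W\to O$ such that $c\circ u$ lies in $\cC$. The ideal generated by $u(W)$ contains some $Y^n$. Let $y_n:Y^n\to O$ be the inclusion. There is an epimorphism $e:Y'\to Y^n$ in $\cE$ such that $y_n\circ e$ factors through $u$ in $\cC$. Then $c\circ y_n\circ e$ lies in $\Hom(Y',O)$ and vanishes on $\ker e$. So $c\circ y_n\in\Hom(Y^n,O)$. These spaces have countable dimension, and $c$ is determined by $c\circ y_n$. Thus $\mathbb{K}$ has countable dimension over the uncountable field $\mk$, and $\mathbb{K}=\mk$.

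By incompressibility, $\cE\to\cA$ is full. So $\Hom(A,\unit)=\Hom(A,O)$ for all $A$, and $O=\unit$.
\end{proof}

Applying this to $\Sym L$, we see that an invertible object $L$ with self-braiding $1$ is trivial. So the only invertible objects of $\cE$ are $\unit$ and $\Pi$.

\begin{lemma}\label{LemSimple}
Every simple object $L$ of $\cE$ lies in $\cV$.
\end{lemma}
\begin{proof}
Assume $L\neq\unit$. Every point of $\Sym L$ kills $L$, so $\Sym L$ has finite length by Lemma~\ref{LemNull}. Its top component $\Sym^NL$, with $N\ge1$, lies in the object of integrals of this Hopf algebra. That object is invertible \cite{Ta}. Hence $(\Sym^NL)^{\otimes2}\cong\unit$.

Let $\cB$ be the tensor subcategory generated by $L$. For a tensor functor $G:\cB\to\cE$, consider the algebra
$$O_G=\int^{A\in\cB}G(A)^\ast\otimes A,$$
see \cite[\S8]{De}. Its points are the monoidal isomorphisms between the inclusion and $G$. If $\cB$ is written as the category of finite dimensional comodules over a coalgebra $C$, then $O_G$ is the image of the bicomodule $C$ under an exact faithful functor from $\mathrm{Ind}(\cB\boxtimes\cB)$. So $O_G\neq0$, and $\cB$ is finite if $O_G$ has finite length.

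First let $G$ be the inclusion and $O=O_G$. A point is determined by the scalar $c$ by which it acts on $L$, and $c^{2N}=1$. So there are finitely many points. Let $\mathfrak{n}$ be the intersection of their kernels. Choose a generating subobject $O_0\supset\unit$ of finite length which surjects onto $O/\mathfrak{n}$, and set $Y=\mathfrak{n}\cap O_0^2$. Then $O_0^2\subseteq O_0+Y$, so $O=\sum_jO_0Y^j$. By Lemma~\ref{LemNull}, $Y$ is nilpotent. Hence $O$ has finite length and $\cB$ is finite.

Theorem~\ref{ThmCited}(ii) now gives $G:\cB\to\cV\subset\cE$. By Lemma~\ref{LemNull} with $Y=\unit$, the algebra $O_G$ has a point. So $L\cong G(L)\in\cV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmPrime}]
Let $\sP$ be a non-zero prime. By Lemma~\ref{LemMod}, Corollary~\ref{CorFrac} applies. Apply Theorem~\ref{ThmCited}(i) to $\cA_\sP\boxtimes\cV$. By (V2) we obtain $\cE\supset\cV$ as above, and $F:\cD\to\cE$ with $\mathrm{Ob}$-kernel $\sP$. By Lemma~\ref{LemSimple}, $[F(U)]$ is the class of an object of $\cV$.

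For $\cD=\PD$ we have $F(\Pi)\cong\Pi$ and $F(U)\cong\Pi F(U)^\ast$. By (V3), it follows that $[F(U)]=[X\oplus\Pi X^\ast]$ for some $X\in\Lambda^+$. In both cases Lemma~\ref{LemGenK} concludes the proof.
\end{proof}

\section{Alternating powers}\label{SecAlt}

\begin{thm}\label{ThmNec}
If $X,Y\in\Lambda_r^+$ and $X\spz Y$, then $X\succeq_rY$.
\end{thm}

\subsection{Tensor powers of projective objects}
The monoidal equivalence $D^b(\Rep SL_2)\simeq K^b(\Tilt SL_2)$ extends $\Sigma_r$ to a monoidal triangulated functor
$$\mathbf{\Sigma}_r:D^b(\Rep SL_2)\to D^b(\cV_r).$$

\begin{lemma}\label{LemTwist}
If $r\ge2$ and $\mathbf{\Sigma}_{r-1}(N)=0$ for an $SL_2$-module $N$, then $\mathbf{\Sigma}_r(N^{(1)})=0$.
\end{lemma}
\begin{proof}
Represent $\St_{r-2}\otimes N$ by a minimal bounded complex $C$ with terms in $I_{r-2}$. By (V1), $\Sigma_{r-1}C$ is a minimal complex of projective objects. It is bounded and acyclic, so it is zero. Thus $C$ has terms in $I_{r-1}$. Then $\St_{r-1}\otimes N^{(1)}$ is represented by $\St_1\otimes C^{(1)}$, which has terms in $I_r$. As $\Sigma_r\St_{r-1}\ne0$, the claim follows.
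\end{proof}

\begin{prop}\label{PropFree}
Let $P,Q\in\cV_r$ be projective and $0<i<p^r$. Then $\Hom(Q,P^{\otimes i})$ is a projective $\mk\mS_i$-module.
\end{prop}
\begin{proof}
For $T\in I_{r-1}$ and a strict polynomial functor $\Theta$ of degree $i$, set $\Psi(\Theta)=\mathbf{\Sigma}_r(\Theta(T))$. We prove the following claim by induction on $r$:
\begin{quote}
$\Psi$ is an exact functor to $\cV_r\subset D^b(\cV_r)$, and it factors through the Schur functor to $\mk\mS_i$-modules.
\end{quote}
The claim implies that the induced functor on $\mk\mS_i$-modules is $(\Sigma_rT)^{\otimes i}\otimes_{\mk\mS_i}-$. Its exactness proves the proposition. The claim also implies that $\Psi=0$ if $T\in I_r$.

Let $\Theta$ be simple and killed by the Schur functor, so that its highest weight is not $p$-restricted. Then $r\geq2$. By Steinberg's tensor product theorem,
$$\Theta(T)\cong\Theta_0(T)\otimes\Theta_1(T)^{(1)},\qquad 0<\deg\Theta_1<p^{r-1}.$$
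By induction, $\mathbf{\Sigma}_{r-1}(\Theta_1(T))=0$. So $\Psi(\Theta)=0$ by Lemma~\ref{LemTwist}.

For arbitrary $\Theta$, there is a morphism to $\Theta$ from a sum of copies of the tensor power $\otimes^i$ whose cokernel is killed by the Schur functor. Let $\Theta'$ be its kernel. Since $\Psi(\otimes^i)$ is concentrated in degree zero, we get $H^n\Psi(\Theta)\cong H^{n+1}\Psi(\Theta')$ for $n\ge1$. There are finitely many simple functors of degree $i$, so $H^n\Psi=0$ for $|n|$ large. Hence $H^n\Psi=0$ for all $n\ge1$. The dual argument, using that $\otimes^i$ is also injective, treats $n\le-1$. So $\Psi$ is exact and kills the kernel of the Schur functor.
\end{proof}

\subsection{Power sums}
For an object $W$ in a tensor category, let $\mathrm{A}^iW$ be the image of the antisymmetriser on $W^{\otimes i}$. Write the power sum $\mathsf{p}_j$ as a polynomial in the elementary symmetric functions $\mathsf{e}_i$. Substituting $[\mathrm{A}^iW]$ for $\mathsf{e}_i$ defines an element $\mathsf{p}_j(W)$ of the Grothendieck ring.

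\begin{lemma}\label{LemPower}
Let $\cA$ be a tensor category and $W=B\boxtimes P\in\cA\boxtimes\cV_r$, with $P$ projective. Then
$$\mathsf{p}_j(W)=\psi^j[W]\quad\mbox{if $p\nmid j$},\qquad\mathsf{p}_j(W)=0\quad\mbox{if $p\mid j$ and $p^r\nmid j$}.$$
\end{lemma}
\begin{proof}
For a $\mk\mS_i$-module $M$, let $\mathbf{N}(M)$ be the image of the norm map
$$(M\otimes W^{\otimes i})_{\mS_i}\to(M\otimes W^{\otimes i})^{\mS_i}.$$
Source and target are monoidal functors of $M$ for the induction product, and the norm is a monoidal transformation. So $\mathbf{N}$ is a monoidal functor. It sends the $i$th sign module to $\mathrm{A}^iW$.

Restrict $\mathbf{N}$ to the Karoubian monoidal subcategory generated by the sign modules. Its indecomposable objects are the Young modules tensored with the sign. They lift to characteristic zero together with their morphisms. Their ordinary characters identify the split Grothendieck ring with the ring of symmetric functions, in such a way that the $i$th sign module is $\mathsf{e}_i$ and $\psi^m\mathsf{p}_j=\mathsf{p}_{mj}$. Consequently
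$$\mathsf{p}_{mj}(W)=\psi^m\mathsf{p}_j(W)\qquad\mbox{for $p\nmid m$}.$$
As $\mathsf{p}_1(W)=[W]$, it remains to treat $j=p^s$ with $0<s<r$.

Choose an exact faithful functor $\omega$ from $\cA$ to vector spaces, and a projective generator $Q$ of $\cV_r$. The exact faithful functor $\omega\boxtimes\Hom(Q,-)$ sends $W^{\otimes j}$ to $\omega(B^{\otimes j})\otimes\Hom(Q,P^{\otimes j})$. This $\mk\mS_j$-module is projective by Proposition~\ref{PropFree}. So $\mathbf{N}$ is exact on $\mk\mS_j$-modules. The ordinary character $\mathsf{p}_j$ is supported on $j$-cycles, so its Brauer character is zero. Hence $\mathsf{p}_j(W)=0$.
\end{proof}

\subsection{The inequalities}
A projective object $Q$ of $\cV_r$ is isomorphic to $\Sigma_rT_Q$ for a unique $T_Q\in I_{r-1}$ with no non-zero summand in $I_r$. All weights $w$ of $T_Q$ satisfy $|w|\le p^r-2$. Set $d(Q)=\dim T_Q$.

\begin{prop}\label{PropIneq}
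If $X,Y\in\cV_r$ are semisimple and $X\spz Y$ for $\OB_t$, then $d(X\otimes P)\ge d(Y\otimes P)$ for every projective $P\in\cV_r$.
\end{prop}
\begin{proof}
Set $\sP=\sP_Y$. The ideal $J_\sP$ contains the kernels of both $F_Y$ and $F_X$. In particular, Corollary~\ref{CorFrac} applies, and $\phi_Y$ factors through $[\cA_\sP]$. Let $\phi=\phi_Y\otimes\FP$ on $[\cA_\sP\boxtimes\cV_r]$, and set $W=U\boxtimes P$.

For $n>d(X\otimes P)$, the antisymmetriser vanishes on $T_{X\otimes P}^{\otimes n}$, and hence on $(X\otimes P)^{\otimes n}$. In a tensor category, the map $\End(A)\otimes\End(B)\to\End(A\otimes B)$ is injective. So
$$\sum_\sigma\mathrm{sgn}(\sigma)\,\sigma\otimes\sigma\;\in\;(\ker F_X)\otimes\End(P^{\otimes n})\;\subseteq\;J_\sP\otimes\End(P^{\otimes n}).$$
Thus $\mathrm{A}^nW=0$, and we can write
$$\sum_i\phi(\mathrm{A}^iW)z^i=\prod_{i=1}^N(1+x_iz),\qquad x_i\in\mathbb{C}^\times,\quad N\le d(X\otimes P).$$

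Let $f$ be the character of $T_{Y\otimes P}$ and $q=q_r$. For $p\nmid j$ we have $f(q^j)=\FP\psi^j[Y\otimes P]=\phi(\psi^j[W])$. For $p\mid j$ and $p^r\nmid j$ we have $f(q^j)=0$, because $\chi_{p^{r-1}}$ divides $f$. By Lemma~\ref{LemPower},
$$\sum_ix_i^j=f(q^j)\qquad\mbox{for all $j\ge1$ with $p^r\nmid j$}.$$
Let $\mu:\mathbb{C}^\times\to\mZ$ be the multiplicity function of the $x_i$ minus that of the $q^w$, where $w$ runs over the weights of $T_{Y\otimes P}$. By the Vandermonde determinant, $\mu$ is invariant under multiplication by $p^r$th roots of unity.

Each orbit of these roots of unity contains a point which is not of the form $q^w$ with $|w|\le p^r-2$. Indeed, the two orbits inside the group generated by $q$ contain $q^{p^r}$ and $q^{p^r-1}$. At such a point $\mu\ge0$. Hence $\mu\geq0$ everywhere, and $N\ge d(Y\otimes P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmNec}]
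First let $\cD=\OB_t$. By (V4), the quotient of $[\cV_r]$ by $2-v_r$ is $\mZ/p$, and the quotient map is the categorical dimension. So $X-Y=(2-v_r)Z$ for a unique $Z\in[\cV_r]$.

The split Grothendieck group of projective objects is a $[\cV_r]$-module, and $d$ is a linear form on it. For $Q$ projective, the summands of $T(1)\otimes T_Q$ in $I_r$ are copies of $\St_r$, one for each summand $T(p^r-2)$ of $T_Q$. By (V2),
$$d\big((2-v_r)[Q]\big)=p^r\dim\Hom(Q,\Pi).$$
Let $P$ be the projective cover of $\Pi L$, for $L$ simple. For $L'$ simple, $\Hom(L'\otimes P,\Pi)$ has dimension one if $L'\cong L$, and is zero otherwise. So $d(X\otimes P)-d(Y\otimes P)$ is $p^r$ times the coefficient of $L$ in $Z$. Proposition~\ref{PropIneq} gives $Z\ge0$.

For $\cD=\PD$, pull back along the functor $\OB_0\to\PD$ with $U\mapsto U$. This gives $(1+[\Pi])(X-Y)=(2-v_r)\widehat Z$ in $[\cV_r]$, with $\widehat Z\ge0$. By uniqueness, $\widehat Z$ is invariant under $\Pi$. So $\widehat Z=(1+[\Pi])Z$ with $Z\ge0$, and $X-Y=(2-v_r)Z$ in $\Lambda_r$.
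\end{proof}

\section{Degenerations}\label{SecDeg}

\begin{thm}\label{ThmSuf}
If $X,Y\in\Lambda_r^+$ and $X\succeq_rY$, then $X\spz Y$.
\end{thm}

\subsection{Sums and products}

\begin{lemma}\label{LemOps}
If $X\spz Y$ for $\cD$, then $X+W\spz Y+W$ for all $W\in\Lambda^+$. If $X\spz Y$ in the general linear case, then $LX\spz LY$ in both cases, for every simple $L\in\cV$.
\end{lemma}
\begin{proof}
For a pseudo-tensor category $\cC$, let $\cC\otimes\cV$ be the Karoubi envelope of the naive tensor product. Its indecomposable objects are of the form $A\boxtimes B$. So if two monoidal functors $\cC\to\cV$ have nested $\mathrm{Ob}$-kernels, so do the induced functors $\cC\otimes\cV\to\cV$.

For the first claim, pull back along the functor with $U\mapsto(U\boxtimes\unit)\oplus(\unit\boxtimes W)$ in the general linear case. In the periplectic case we may take $W\in\cV^+$, and we use
$$\PD\to\PD\otimes\cV^+,\qquad U\mapsto(U\boxtimes\unit)\oplus(\unit\boxtimes W)\oplus(\Pi\boxtimes W^\ast).$$
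For the second claim, send $U$ to $U\boxtimes L$, respectively to $(U\boxtimes L)\oplus(U^\ast\boxtimes\Pi L^\ast)$.
\end{proof}

\subsection{Modules for the additive group}
Fix $r$ and restrict $SL_2$-modules to a root subgroup $\mG_a$. We call a $\mG_a$-module {\em free} if it is free over the $r$th Frobenius kernel $\mG_{a(r)}$. A tilting module is free if and only if it is in $I_r$. Indeed, $\St_r$ is free, while the integral of $\mG_{a(r)}$ kills $T(i)$ for $i<p^r-1$ for reasons of weight.

Let $\mathcal{G}$ be the rational split Grothendieck ring of the stable category of $\mG_{a(r)}$. Restriction of tilting modules gives a homomorphism to $\mathcal{G}$ from the reduced algebra $\mQ[x+x^{-1}]/(\chi_{p^r})$. In this algebra, let $e$ be the idempotent which generates the same ideal as $\chi_{p^{r-1}}$. It is fixed by the Adams operations, and it cuts out $\mQ\otimes[\cV_r]$. We obtain a homomorphism
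$$\iota:\mQ\otimes[\cV_r]\to e\mathcal{G}$$
which commutes with the Adams operations. We say that a $\mG_a$-module $N$ has {\em type} $X\in\cV_r$ if $e[N]=e[N^\ast]=\iota[X]$.

\begin{lemma}\label{LemType}
Let $N$ have type $X$, with $\dim N=\dim X=t$ in $\mk$. For $A\in\OB_t$, let $A(N)$ be its image under $U\mapsto N$. Then $A\in\sP_X$ if and only if $\St_{r-1}\otimes A(N)$ is free.
\end{lemma}
\begin{proof}
By Lemma~\ref{LemGenK}, $e[A(N)]=\iota[F_X(A)]$. Let $Q$ be the projective object $\Sigma_r\St_{r-1}\otimes F_X(A)$. Then $[\St_{r-1}\otimes A(N)]=\iota[Q]=[T_Q]$ in $\mathcal{G}$. This class vanishes if and only if $T_Q=0$.
\end{proof}

Two commuting operators $z_0,z_1$ on $N$ with $z_i^p=0$ define a $\mG_a$-module by $s\mapsto\exp(sz_0)\exp(s^pz_1)$. Set
$$B_j=(\ker z_1\cap\im z_1^{j-1})/(\ker z_1\cap\im z_1^{j}),$$
with its action of $z_0$. Let $J_j$ be a Jordan block of size $j$, on which $z_1$ acts. The splitting result in \cite[Section~3]{CF}, in the case of two operators, is an isomorphism of $\mG_a$-modules
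\begin{equation}\label{eqCF}
\St_1\otimes N\;\cong\;\bigoplus_{j=1}^p\St_1\otimes(B_j\boxtimes J_j).
\end{equation}

For a partition $\nu$ with parts at most $p$, set $\ell_\nu=\sum_i\ell_{\nu_i}$. If $|\nu|\ge2$, let $\nu^-$ be obtained by removing a box from a largest part, twice in succession.

\begin{prop}\label{PropMoves}
In the general linear case, we have
\begin{enumerate}[(i)]
\item $\ell_\nu\spz\ell_{\nu'}$, if $\nu'$ dominates $\nu$ and both have parts at most $p$;
\item $\ell_\nu\spz\ell_{\nu^-}+v_{r-1}$, if $r\ge2$ and $|\nu|\ge2$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a vector space $N$ of dimension $|\nu|$ and $A\in\sP_{\ell_\nu}$. The vector space $A(N)$ does not depend on $(z_0,z_1)$. Freeness of $\St_{r-1}\otimes A(N)$ is an open condition on this pair, as it means that the integral has the largest possible rank.

If $z_1=0$ and $z_0$ has Jordan type $\nu$, then $N$ is the restriction of $\bigoplus_iT(\nu_i-1)$, so it has type $\ell_\nu$. By Lemma~\ref{LemType}, the open condition holds at this pair. Part (i) follows, because $z_0$ lies in the closure of the nilpotent orbit of type $\nu'$.

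For (ii), let $w$ span the socle of a largest Jordan block of $z_0$. Let $\xi$ be the linear form on $N/\mk w$ dual to the generator of a largest Jordan block there. Set $z_1=\epsilon\,w\otimes\xi$. Then $z_1^2=z_0z_1=z_1z_0=0$, and the open condition holds for some $\epsilon\ne0$. For this $\epsilon$, the operator $z_0$ has Jordan type $\nu^-$ on $B_1$, and $B_2\boxtimes J_2$ is the restriction of $T(1)^{(1)}$.

The module $\St_1\otimes T(1)^{(1)}$ is tilting, with character $\chi_p\cdot(x^p+x^{-p})$. Since $r\ge2$, the class $e[\St_1]$ is invertible in $e\mathcal{G}$. So \eqref{eqCF} and its dual show that $N$ has type $\ell_{\nu^-}+v_{r-1}$. Now apply Lemma~\ref{LemType} again.
\end{proof}

\subsection{A periplectic degeneration}

\begin{prop}\label{PropOdd}
For $\cD=\PD$, $r=1$ and $1\le b<p/2$, we have $\ell_b\spz\ell_{b-1}$.
\end{prop}
\begin{proof}
Consider the Hopf algebra $\mk[[\epsilon]][y]/(y^p)$, with $y$ primitive. Let $\cB$ be the stable category of its modules which are free of finite rank over $\mk[[\epsilon]]$. It is rigid and Krull--Schmidt, and the syzygy $\Omega\unit$ is an odd line.

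Taking the special fibre, or the geometric generic fibre, and then semisimplifying gives two monoidal functors from $\cB$ to $\Ver_p$. The second is defined over a larger field. Both send a Jordan block of size $c$ to $\ell_c$. A module whose special fibre is free is itself free, so the first functor kills no non-zero object of $\cB$.

Let $M$ be the cokernel of the matrix
$$\Delta=\begin{pmatrix}y^b&\epsilon y^{b-1}\\0&y^{p-b}\end{pmatrix},\qquad\det\Delta=y^p,$$
over $\mk[[\epsilon]][y]$. Its special fibre has Jordan type $(p-b,b)$, and its generic fibre has type $(p-b+1,b-1)$. It is indecomposable, since otherwise it would be a sum of two cyclic modules and the two types would agree.

The syzygy $\Omega M$ is the cokernel of the adjugate of $\Delta$. The dual $M^\ast$ is the cokernel of the transpose of $\Delta(-y)$. These two matrices agree up to permuting rows and columns and changing their signs. Hence $M^\ast\cong\Omega\unit\otimes M$ in $\cB$, and there is a non-degenerate pairing $M\otimes M\to\Omega\unit$. As $\End_\cB(M)$ is local, either its symmetric or its antisymmetric part is non-degenerate.

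We obtain a monoidal functor $\PD\to\cB$ which sends $U$ to $M$ or to $\Omega\unit\otimes M$. In either case the two fibres of this object have classes $(1+[\Pi])\ell_b$ and $(1+[\Pi])\ell_{b-1}$. By Lemma~\ref{LemGenK}, the $\mathrm{Ob}$-kernel of $\PD\to\cB$ equals $\sP_{\ell_b}$ and is contained in $\sP_{\ell_{b-1}}$.
\end{proof}

\subsection{Generating the order}

\begin{proof}[Proof of Theorem~\ref{ThmSuf}]
We use induction on $r$, and apply Lemma~\ref{LemOps} without further comment.

Let $r=1$, and use induction on the sum of the coefficients of $Z\ne0$. Consider first the general linear case. Write $Z=\sum z_c\ell_c$, with $z_0=z_p=0$. Let $[b,a]$ be a maximal interval on which $z_c$ takes its largest value. The coefficient of $\ell_c$ in $X$ is at least $2z_c-z_{c-1}-z_{c+1}$, so $X\ge\ell_a+\ell_b$. Set
$$X'=X-(2-v_1)(\ell_b+\dots+\ell_a)=X-\ell_a-\ell_b+\ell_{a+1}+\ell_{b-1}.$$
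Then $X\spz X'$ by Proposition~\ref{PropMoves}(i), and $X'\succeq_1Y$ with smaller $Z$.

In the periplectic case, choose $[b,a]$ in the same way for $(1+[\Pi])Z\in[\cV_1]$. If $a+b\ne p$, the mirror interval $[p-a,p-b]$ is disjoint from $[b,a]$, and the same $X'$ works in $\Lambda_1$. If $a+b=p$, take $X'=X-\ell_b+\ell_{b-1}$ and use Proposition~\ref{PropOdd}.

Now let $r\ge2$. Take $\delta$ as in Lemma~\ref{LemRec}, and use induction on the sum of its coefficients. Write $X=\sum_LL\,\ell_{\nu(L)}$, where $L$ runs over the basis of $\Lambda_{r-1}$. The coefficient of $L$ in $\rho_c(X)$ is $\sum_i\max(\nu(L)_i-c,0)$. We distinguish three cases.

{\em Case 1: some $L$ occurs in $\delta$ and has $|\nu(L)|\ge2$.} Obtain $X'$ from $X$ by replacing $L\ell_{\nu(L)}$ by $L(\ell_{\nu(L)^-}+v_{r-1})$. Then $X\spz X'$ by Proposition~\ref{PropMoves}(ii). We have $\rho_0(X')=\rho_0(X)-(2-v_{r-1})L$. For $c>0$, the coefficient of $L$ in $\rho_c$ either drops by two or becomes zero, and the other coefficients do not change. So $X'\succeq_rY$, with $\delta$ replaced by $\delta-L$.

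{\em Case 2: $\delta\neq0$, and $|\nu(L)|\le1$ for all $L$ which occur in $\delta$.} Let $X^\circ\in\Lambda_{r-1}^+$ be the part of $\rho_0(X)$ on the support of $\delta$. By assumption it is a summand of $X$. Set $Y^\circ=X^\circ-(2-v_{r-1})\delta$. It agrees with $\rho_0(Y)$ on the support of $\delta$ and with $v_{r-1}\delta$ elsewhere, so $Y^\circ\ge0$. By induction on $r$, we have $X^\circ\spz Y^\circ$. Hence $X\spz X':=X-X^\circ+Y^\circ$. We have $\rho_0(X')=\rho_0(Y)$. For $c>0$, the element $\rho_c(X')=\rho_c(X)$ vanishes on the support of $\delta$, and is at most $\rho_c(Y)$ elsewhere. So $X'\succeq_rY$, with $\delta$ replaced by $0$.

{\em Case 3: $\delta=0$.} Lemma~\ref{LemRec} now says that, for each $L$, the partition attached to $Y$ has the same size as $\nu(L)$ and dominates it. Apply Proposition~\ref{PropMoves}(i).
\end{proof}

\section{Main theorems}\label{SecMain}

In this section $\cD$ is $\PD$ or $\OB_t$. In the second case we only consider elements of $\Lambda^+$ of dimension $t$.

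\subsection{Prime ideals and their inclusions}

\begin{thm}\label{ThmMain1}
The assignment $X\mapsto\sP_X$ is a bijection from $\Lambda^+$ to the set of non-zero prime thick ideals of $\cD$. For all $r\ge1$ and $X,Y\in\Lambda^+_r$, we have
$$\sP_X\subseteq\sP_Y\quad\Longleftrightarrow\quad X-Y\in(2-v_r)\Lambda_r^+.$$
\end{thm}
\begin{proof}
The criterion combines Theorems~\ref{ThmNec} and~\ref{ThmSuf}, and it implies injectivity. In $[\cV_1]$ we have $p=(2-v_1)\sum_c(p-c)\ell_c$. So $\sP_{X+p}\subsetneq\sP_X$, which shows that $\sP_X\ne0$. Surjectivity is Theorem~\ref{ThmPrime}.
\end{proof}

In particular, $\succeq_r$ does not depend on $r$. We denote it by $\succeq$.

\subsection{Cells and thick ideals}
Let $\Gamma\subset\Lambda^+$ be the poset of multiplicity free elements. For $\PD$, these are the finite sets of sequences $\ba$ as in (V3) with $a_1<p/2$.

\begin{thm}\label{ThmMain2}
For every indecomposable $R\in\cD$ there is a unique $Y(R)\in\Gamma$ such that, for all $X\in\Lambda^+$,
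$$F_X(R)\ne0\quad\Longleftrightarrow\quad X\succeq Y(R).$$
This gives a bijection between the cells of $\cD$ and $\Gamma$, and $R'\in\langle R\rangle$ if and only if $Y(R')\succeq Y(R)$. The lattice of thick ideals of $\cD$ is isomorphic to the lattice of upward closed subsets of $\Gamma$. A subset $\Omega$ corresponds to the ideal whose indecomposable objects are the $R$ with $Y(R)\in\Omega$.
\end{thm}
\begin{proof}
Diagrams with a given number of strands act linearly independently on super vector spaces of large dimension. So $R\notin\sP_{n}$ for some $n=n\cdot\unit$, and the prime $\sQ_R\supseteq\sP_n$ is non-zero. By Theorem~\ref{ThmMain1}, $\sQ_R=\sP_{Y(R)}$ for a unique $Y(R)\in\Lambda^+$. We have $R\notin\sP_X$ if and only if $\sP_X\subseteq\sQ_R$. So all claims follow once we show that the elements $Y(R)$ are precisely the multiplicity free ones.

Suppose that $X=Y(R)\ge2L$ for a simple $L$. For large $s$, set $X_s=X-(2-v_s)L\prec X$. Then $\phi_{X_s}(R)=0$. We have $\FP(\psi^jv_s)=2\cos(\pi j/p^s)$, which tends to $2$ as $s\to\infty$. By Lemma~\ref{LemGenK}, $\phi_{X_s}(R)$ tends to $\phi_X(R)>0$. This is a contradiction.

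Conversely, let $X\in\Lambda_r^+$ be multiplicity free. Take $Y\prec X$ in $\Lambda_s^+$, with $s>r$. Lemma~\ref{LemRec} gives $Y\preceq\rho_0(Y)\preceq X$. If $\rho_0(Y)=X$, then multiplicity freeness forces $Y=X$. So $\rho_0(Y)\prec X$. By iteration, every $Y\prec X$ lies below an element of
$$\{Y'\in\Lambda_r^+\,|\,Y'\prec X\}.$$
This set is finite, since its elements satisfy $\FP(Y')\le\FP(X)$. For each $Y'$ in it, choose an object in $\sP_{Y'}$ but not in $\sP_X$. The tensor product of these objects has an indecomposable summand $R\notin\sP_X$. This $R$ lies in every prime which strictly contains $\sP_X$. Hence $\sQ_R=\sP_X$.
\end{proof}

\begin{ex}
For $\PD$, the elements of $\Lambda_1^+$ are the $\ell_\lambda$, for partitions $\lambda$ with parts less than $p/2$. In $\Lambda_1$ we have
$$\ell_a=(2-v_1)\sum_{0<c<p/2}\min(a,c)\,\ell_c.$$
So $\ell_\lambda\succeq\ell_\mu$ if and only if $\sum_i\min(\lambda_i,c)\ge\sum_i\min(\mu_i,c)$ for all $c$. The cells in $\Lambda_1^+$ are the strict partitions. For $p\ge11$ the cells $(4)$ and $(2,1)$ are incomparable. Unlike in characteristic zero, the thick ideals then do not form a chain.
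\end{ex}

\subsection{The periplectic supergroup and tilting modules}
For $Y=\sum_\ba m_\ba L_\ba\in\Lambda^+$, set $\|Y\|=\sum_\ba m_\ba\prod_sa_s$.

\begin{cor}
An indecomposable object $R\in\PD$ is killed by the functor to $\Rep P(n)$ if and only if $\|Y(R)\|>n$.
\end{cor}
\begin{proof}
The $\mathrm{Ob}$-kernel of this functor is $\sP_n$. Since $\rho_c(n)=0$ for $c>0$, Lemma~\ref{LemRec} shows that $n\succeq Y$ if and only if $n\succeq\rho_0(Y)$. As $\|\rho_0(Y)\|=\|Y\|$, we are reduced to $Y\in\Lambda_1^+$. There the above example shows that $n\succeq Y$ if and only if $\|Y\|\le n$.
\end{proof}

\begin{cor}
Let $p>n$. The poset of cells of $\Tilt GL_n$, ordered by reverse inclusion of the ideals they generate, is isomorphic to the poset of multiplicity free $Y\in[\cV]$ with $\|Y\|=n$ under the dominance order. The thick ideals of $\Tilt GL_n$ correspond to its upward closed subsets.
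\end{cor}
\begin{proof}
The functor $\OB_n\to\Tilt GL_n$ is full by \cite{DP}. It is essentially surjective, because the exterior powers of the natural module and its dual are summands of tensor powers. Its $\mathrm{Ob}$-kernel is $\sP_n$. So the cells of $\Tilt GL_n$ are the $Y\in\Gamma$ with $n\succeq Y$.

As before, this condition reduces to $Y\in\Lambda_1^+$. If $n-Y=(2-v_1)Z$, then $n-\|Y\|$ is $p$ times the coefficient of $\ell_{p-1}$ in $Z$. Since $n<p$, this forces $\|Y\|=n$. Conversely, every partition of $n$ dominates $(1^n)$, so $\|Y\|=n$ implies $n\succeq Y$ by Proposition~\ref{PropMoves}(i).
\end{proof}

Grouping the sequences $\ba$ by $a_1$ gives a partition of $n$, together with a label of the same kind for the reductive centraliser of the corresponding nilpotent matrix. This is the form of the recursive labelling proposed in \cite{AHR}, and Lemma~\ref{LemRec} supplies the order on it.

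\end{document}
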